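# A sharp threshold for generating finite classical groups from prescribed conjugacy classes

Claude

*Autonomous unpublished manuscript*

**Abstract.** Choose $x_1,\dots,x_k$ at random from arbitrary prescribed conjugacy classes of a finite classical group with natural module $\mathbb F_q^n$. Let $\nu(x_i)$ be the codimension of the largest eigenspace of $x_i$. If $\sum\nu(x_i)<n$, the elements never generate. We prove that they fail to generate with probability at most $q^{\,n-\sum\nu(x_i)+O(k)}$, uniformly in $n$, $q$ and the classes. For pairs we also analyse the critical window. For bounded $q$ this gives a necessary and sufficient condition for the probability of generation to tend to $1$.

## 1. Introduction

Let $F$ be a finite field of order $q$ and characteristic $p$, let $K$ be its algebraic closure, and let $V=F^n$ with $n\ge3$. Let $I$ be one of $\mathrm{GL}(V)$, $\mathrm{GU}(V)$, $\mathrm{Sp}(V)$, $\mathrm O(V)$, and let $\Omega$ be $\mathrm{SL}(V)$, $\mathrm{SU}(V)$, $\mathrm{Sp}(V)$, $\Omega(V)$ respectively. We call the last three the *form cases*. In the unitary case $q$ is a square, and in the orthogonal case the polar form is nondegenerate.

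A *class* is an orbit of $\Omega$ acting on $I$ by conjugation. Fix classes $C_1,\dots,C_k$ with $k\geq2$, choose $x_i\in C_i$ independently and uniformly, and put $H=\langle x_1,\dots,x_k\rangle$. How likely is it that $H\ge\Omega$?

### Previous results

* Two uniformly random elements generate with probability tending to $1$ (Kantor–Lubotzky [KLu]). In large rank, so do random elements of fixed prime orders, not both $2$ (Liebeck–Shalev [LS]). Fulman, Garzoni and Guralnick [FGG] treat one fixed element and one uniformly random element.
* Recognition algorithms lead to classes of *stingray elements*, which act irreducibly on a subspace of dimension $e$ and trivially on a complement. Praeger, Seress and Yalçınkaya [PSY] treated conjugate pairs with $e=n/2$, and Glasby, Niemeyer, Praeger and Zalesski [GNPZ] improved their estimates. Glasby, Niemeyer and Praeger [GNP] recently treated all pairs with $e_1+e_2=n>8$ and $e_i\geq 2$. These results rely on element orders being divisible by primitive prime divisors.
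* For algebraic groups, the tuples of classes that can generate a dense subgroup were determined by Gerhardt [Ge] for $\mathrm{SL}_n$. Burness, Gerhardt and Guralnick [BGG] did the same for $\mathrm{Sp}_n$ and $\mathrm{SO}_n$, for classes of prime order modulo the centre. The consequences for finite groups concern fixed $n$ and $q\to\infty$.
* For pairs of classes in symmetric groups, Eberhard and Garzoni [EG] gave a criterion for almost sure generation, assuming $o(n^{2/3})$ fixed points.

We know of no earlier result covering arbitrary classes of classical groups over a fixed finite field.

### New results

For $\lambda\in K$, let $\mu_\lambda(x)$ be the dimension of the $\lambda$-eigenspace of $x$ on $V\otimes K$. Put $\mu(x)=\max_\lambda\mu_\lambda(x)$ and $\nu(x)=n-\mu(x)$, and set
$$a=\nu(x_1)+\dots+\nu(x_k)-n .$$
If $a<0$, the $x_i$ have a common eigenvector over $K$, so $H\not\ge\Omega$. Up to an additive constant, this necessary condition is sufficient. Below, $C$ and $c$ are positive absolute constants.

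**Theorem 1.** *For all classical groups and all classes,*
$$\mathbb P(H\not\ge\Omega)\le q^{\,Ck-a}\qquad\text{and}\qquad \mathbb P(H\not\ge\Omega)\le q^{\,C-\min(a,\,n/2)} .$$

The exponent $-a$ is best possible, by Lemma 8.1.

To describe what happens for small $a$, call the tuple *obstructed* if one of the following holds.

* **(O1)** $V$ or $V^*$ has a nonzero $H$-submodule on which all but at most one of the $x_i$ act as scalars.
* **(O2)** $I=\mathrm{Sp}(V)$, $q$ is even, and $H$ preserves a quadratic form polarising to the symplectic form.

In either case $H\not\ge\Omega$. When $k=2$, write $x,y$ for $x_1,x_2$, and put
$$r(x)=\min_{\lambda,\lambda'\in K}\operatorname{rk}\,(x-\lambda)(x-\lambda'),\qquad b=r(x)+r(y).$$
If $b=0$, both elements are quadratic, and it is well known that $H$ cannot then be absolutely irreducible.

**Theorem 2.** *For $k=2$ and all classes, the probability that the pair is unobstructed but $H\not\ge\Omega$ is at most $q^{\,C-cb}$.*

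Finally, define
$$\Sigma=\sum_{(\lambda,\lambda')}q^{-d\,(n+1-\mu_\lambda(x)-\mu_{\lambda'}(y))}.$$
The sum is over the $\mathrm{Gal}(K/F)$-orbits of pairs consisting of an eigenvalue of $x$ and an eigenvalue of $y$, and $d$ is the size of the orbit. If $I=\mathrm{Sp}(V)$ and $q$ is even, we add to $\Sigma$ the *extra term* $q^{\mu_1(x)+\mu_1(y)-n}$.

**Theorem 3.** *Take any sequence of classical groups with $q$ bounded and $n\to\infty$, and any pair of classes in each. Then $\mathbb P(H\ge\Omega)\to1$ if and only if $\Sigma\to0$.*

Theorem 1 immediately gives the following existence statements over every finite field.

**Corollary 4.** *There is an absolute constant $C'$ such that the following hold for $n\ge2C'$.*

1. *If $\nu(x)+\nu(y)\ge n+C'$, then $\langle x,y^g\rangle\ge\Omega$ for some $g\in\Omega$.*
2. *For nonscalar $x\in I$, the least number of $\Omega$-conjugates of $x$ generating a group containing $\Omega$ lies between $\lceil n/\nu(x)\rceil$ and $\lceil (n+C')/\nu(x)\rceil$.*

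Part 2 should be compared with the Guralnick–Saxl bound [GS], which is $n$ with a few exceptions and does not depend on $x$.

Our constants are not explicit, so the numerical bounds of [GNP] are not superseded. We do not claim Theorem 3 for unbounded $q$. The classification of finite simple groups enters only through the results quoted at the start of Section 5.

**Method.** As in [KLu, LS], we sum over subgroups that could contain $H$. Near the threshold the estimates must have exactly the right leading term. We obtain such estimates, for elements of arbitrary order, from a convexity property of centraliser dimensions (Sections 3–5). When one generator has bounded $\nu$, we use an equidistribution argument instead (Section 7).

## 2. Random subspaces and obstructions

Implied constants are absolute unless stated otherwise. Theorems 1 and 2 are trivial for bounded $n$ after enlarging $C$, so **we assume throughout that $n$ is large**.

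Let $Z$ be the group of scalars in $I$. Since $\Omega$ is perfect, $H\ge\Omega$ if and only if $ZH\ge\Omega$. If $\nu(x)<n/2$, the largest eigenspace of $x$ is defined over $F$, and in the form cases it is not totally isotropic. Its eigenvalue therefore lies in $Z$, and we may *rescale* the class so that $\nu(x)=\operatorname{rk}(x-1)$.

We use the standard Gauss sum bound. If $\Phi$ is a quadratic form on a finite $\mathbb F_p$-space, and the radical of its polar form has density $\rho$, then
$$\bigl|\mathbb E_v\,e^{2\pi i\Phi(v)/p}\bigr|\le\rho^{1/2}.\tag{2.1}$$

In the form cases, let $\mathcal G_j$ be the additive group of all Hermitian, alternating or quadratic forms on $F^j$, according to the type of $I$. A tuple in $V^j$ determines an element of $\mathcal G_j$, its *Gram form*. In the linear case put $\mathcal G_j=0$.

**Lemma 2.1.** *Let $Y\le V$ have codimension $s$, with $j+s\le n/8$. The number of linearly independent tuples in $Y^j$ with any prescribed Gram form is $(1+O(q^{-n/4}))|Y|^j/|\mathcal G_j|$.*

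*Proof.* First ignore independence; the linear case is then trivial. In the form cases, the characters of $\mathcal G_j$ are indexed by Hermitian, alternating or symmetric matrices $\xi$. Composing a character with the Gram map gives a quadratic phase on $Y^j$ with polar form $\operatorname{Tr}_{F/\mathbb F_p}\sum\xi_{il}(v_i,w_l)$.

The form on $Y$ has rank at least $n-2s$, and at most $q^{2tj}$ matrices $\xi$ have rank $t$. By (2.1) and Fourier inversion, the relative error is at most
$$\sum_{t\ge1}q^{2tj-t(n-2s)/2}=O(q^{-n/4}).$$

In a dependent tuple, some entry is a combination of the others. So at most $2jq^{j-1}|Y|^{j-1}/|\mathcal G_{j-1}|$ dependent tuples have the given Gram form. This is absorbed by the error term, since $|\mathcal G_j|\le q^j|\mathcal G_{j-1}|$. ∎

**Lemma 2.2.** *Let $g\in\Omega$ be uniform. Let $S\le V$ have dimension $j\geq1$, and let $Y\le V$ have codimension $s$.*

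1. *If $j\le n/8$, the $\Omega$-orbit of an ordered basis of $S$ has size at least $q^{jn-O(j^2)}$.*
2. *If $j+s\le n/8$, then $\mathbb P(gS\le Y)=(1+O(q^{-n/4}))q^{-js}$.*
3. *In all cases, $\mathbb P(gS\le Y)\le q^{O(1)-\min(js,3n)}$.*
4. *In all cases, $\mathbb P(gS\cap Y\ne0)\le q^{O(1)+j-s}$.*

*Proof.* Suppose $j\le n/8$. By Witt's theorem, the independent $j$-tuples with a given Gram form make up one $I$-orbit. The stabiliser of such a tuple contains the full classical group of a subspace of dimension at least $n-2j$, so it maps onto $I/\Omega$. The orbit is therefore an $\Omega$-orbit, and Lemma 2.1 gives (1) and (2).

If $j\le48$, (3) follows from (1). If $s\le48$, pass to annihilators. If $j+s\le n/8$, use (2). Otherwise $\max(j,s)>n/16$, and we shrink $S$ or enlarge $Y$ to make $\min(j,s)=48$.

For (4), apply (1) to each nonzero vector of $S$. ∎

**Lemma 2.3.** *Suppose $a\ge0$. The tuple is obstructed with probability at most $q^{O(k)-a}$. If $k=2$, this probability is also at most $q^{O(1)}(\Sigma+nq^{-n})$.*

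*Proof.* Consider (O1) for $V$; the dual case is identical. There are at most $kq^{k-1}$ choices for the exceptional index, say $1$, and for the eigenvalues $\lambda_2,\dots,\lambda_k\in F$ by which the other generators act. Put $s_i=\operatorname{rk}(x_i-\lambda_i)$ and $s=\sum_{i\ge2}s_i$. Then $s\ge a+\mu(x_1)$.

Condition on $x_1$. Some simple $x_1$-submodule must lie in every $\ker(x_i-\lambda_i)$. Let its minimal polynomial $f$ have degree $d$ and root $\lambda$, and put $m=\mu_\lambda(x_1)$. There are at most $2q^{d(m-1)}$ simple submodules for this $f$, and $dm\le n$. By Lemma 2.2(3), the contribution of $f$ is at most
$$q^{O(k)-d(s-m+1)}\quad\text{if all }ds_i\le3n,\qquad\text{and}\qquad q^{O(k)-n-s}\quad\text{otherwise}.$$
There are at most $n$ polynomials $f$, and at most $q^d$ of each degree $d$. As $s-m\ge a$, the sum is at most $q^{O(k)-a}$ when $a\ge1$. For $a=0$ the first assertion is trivial. When $k=2$, the quantities $q^{-d(s-m+1)}$ are terms of $\Sigma$.

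For (O2), the relevant quadratic forms make up an affine space over $\{\phi^2:\phi\in V^*\}$, so $x_i$ fixes at most $q^{\mu_1(x_i)}$ of them. They form two $\Omega$-orbits, each of size at least $q^n/4$. The expected number fixed by $H$ is at most $q^n\prod_i4q^{\mu_1(x_i)-n}$, which satisfies both bounds. ∎

## 3. A superadditive invariant

Let $x$ act on a space $W$. Let $m_{\lambda,l}$ be the number of Jordan blocks of $x$ on $W\otimes K$ with eigenvalue $\lambda$ and size at least $l$, and write $\mathbf m(x|W)=(m_{\lambda,l})$.

The entries of this vector sum to $\dim W$, and the largest is $\mu(x|W)$. No entry increases on passing to a submodule or quotient. Put
$$z(x|W)=\dim\operatorname{End}_x(W)=|\mathbf m(x|W)|^2,$$
abbreviated to $z(W)$ or $z(x)$ when the meaning is clear.

If $U$ is a submodule, then $z(W)\le z(U\oplus W/U)$ by left exactness of Hom. For vectors $\mathbf u,\mathbf v$ and positive numbers $u,v$, Cauchy–Schwarz gives
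$$\frac{|\mathbf u+\mathbf v|^2}{u+v}\le\frac{|\mathbf u|^2}{u}+\frac{|\mathbf v|^2}{v}.\tag{3.1}$$
Hence, for $0<U<W$,
$$\frac{z(W)}{\dim W}\le\frac{z(U)}{\dim U}+\frac{z(W/U)}{\dim (W/U)}.\tag{3.2}$$

For an $H$-module $W$ of dimension $w$, define
$$a(W)=(k-1)w-\sum_i\mu(x_i|W),\qquad \Delta(W)=(k-1)w^2-\sum_iz(x_i|W),\qquad\delta(W)=\frac{\Delta(W)}w,$$
with $\delta(0)=0$. These numbers are unchanged by duality and by field automorphisms. We have $a(V)=a$, and we write $\delta=\delta(V)$, which depends only on the classes.

**Lemma 3.1.** *Let $U\le W$ be $H$-modules.*

1. *$\delta(W)\ge a(W)$ and $\delta(W)\ge\delta(U)+\delta(W/U)$.*
2. *If $a(W)\ge0$, then $\Delta(U)\le\Delta(W)$.*
3. *If the tuple is unobstructed, then $a(W)\ge0$ for every submodule and every quotient $W$ of $V$.*

*Proof.* (1) follows from $z\le\mu w$ and (3.2).

(2) We may assume $0<U<W$. The vectors $\mathbf v_i=\mathbf m(x_i|W)-\mathbf m(x_i|U)$ are nonnegative, with entries summing to $v=\dim(W/U)$. Put $\Delta'=(k-1)v^2-\sum|\mathbf v_i|^2$.

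If $\Delta'\ge0$, then (3.1) gives $\delta(W)\ge\delta(U)$. This suffices because $\delta(W)\ge0$. If $\Delta'<0$, then
$$\Delta(W)-\Delta(U)=2\Bigl((k-1)wv-\sum_i\mathbf m(x_i|W)\cdot\mathbf v_i\Bigr)-\Delta'\ge2v\,a(W)\ge0 .$$

(3) By duality it suffices to consider submodules. If $a(W)<0$, the codimensions of the largest eigenspaces of the $x_i$ on $W\otimes K$ sum to less than $w$, so these eigenspaces share a nonzero vector. All but at most one of them have dimension greater than $w/2$, and so have their eigenvalue in $F$. The span of the Galois conjugates of the common eigenvector is defined over $F$ and gives (O1). ∎

Let $h(x)$ be the largest Jordan block size of $x$, and put $D(x)=\min(\mu(x),h(x))$.

**Lemma 3.2.** *Suppose $a\ge0$.*

1. *$\sum_iD(x_i)\le15\delta+11k$.*
2. *Let $k=2$ and $s=\min(\nu(x),\nu(y))$. Then $\delta\ge s/3$ if $s\le n/3$, and $\delta\ge b/3$ otherwise.*

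*Proof.* Put
$$\gamma(x)=\mu(x)-\frac{z(x)}n=\frac1n\sum_{\lambda,l} m_{\lambda,l}\,(\mu(x)-m_{\lambda,l})\ge0,$$
so that $\delta=a+\sum\gamma(x_i)$. The second largest entry of $\mathbf m(x|V)$ is $\nu(x)-r(x)$. Therefore
$$\gamma(x)\ge\frac{\nu(x)}n\bigl(n-2\nu(x)+r(x)\bigr),$$
and the bracket is nonnegative. In particular, $\gamma(x)\ge\nu(x)/3$ if $\nu(x)\le n/3$. If $k=2$ and $s>n/3$, we obtain $\delta\ge a+(b-2a)/3\ge b/3$. This proves (2).

If $\mu(x)\ge n/6$, each nonzero $m_{\lambda,l}$ with $l\ge12$ is at most $n/12$, and so contributes at least $1/12$ to $\gamma(x)$. Thus $h(x)\le12\gamma(x)+11$.

It remains to show that $\sum_{i\in J}\mu(x_i)\le3\delta$, where $J=\{i:\mu(x_i)<n/6\}$. If $|J|\ge2$, then $a\ge|J|n/3$, which suffices. Suppose $J=\{1\}$. We may assume $a<\mu(x_1)$. Then $\sum_{i\ge2}\nu(x_i)=\mu(x_1)+a\le n/3$, so $\delta\ge\sum_{i\ge2}\gamma(x_i)\ge\mu(x_1)/3$. ∎

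## 4. Reducible subgroups

The next lemma is an elementary finite-field counterpart of the dimension estimates for fixed points on flag varieties due to Springer, Steinberg and Lusztig; see [Lu, §1].

For an $x$-invariant subspace $U$, put
$$w(x,U)=q^{(z(U)+z(V/U)-z(V))/2}.$$
If $U$ is also totally isotropic, put
$$w'(x,U)=q^{(2z(U)+z(U^\perp/U)-z(V))/4}.$$
Define each weight to be $0$ on all other subspaces.

**Lemma 4.1.** *An element $x\in I$ has at most $(2q^{\mu(x)})^j$ invariant subspaces of dimension $j\geq1$. The sum of either weight over all $j$-dimensional subspaces is at most $(D(x)q^3)^j$.*

*Proof.* Write $D=D(x)$. Let $W$ be an $x$-subquotient of $V$. Let $f$ be an irreducible factor, of degree $d$, of the characteristic polynomial on $W$, and write $m_l=m_{\lambda,l}(W)$ for a root $\lambda$ of $f$.

Say that a simple submodule $S$ killed by $f(x)$ has *depth* $l$ if it lies in $f(x)^{l-1}W$ but not in $f(x)^lW$. The number of these is
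$$\frac{q^{dm_l}-q^{dm_{l+1}}}{q^d-1},$$
which is either $0$ or between $q^{d(m_l-1)}$ and $2q^{d(m_l-1)}$. The depths that occur are the distinct Jordan block sizes for $\lambda$, so there are at most $D$ of them.

Such an $S$ is the socle of a cyclic direct summand of composition length $l$. Passing to $W/S$ therefore lowers $m_l$ by one for each root of $f$, and $z(W)-z(W/S)=d(2m_l-1)$. Hence
$$q^{-d/2}\le\sum_Sq^{(z(W/S)-z(W))/2}\le2Dq^{-d/2}.\tag{4.1}$$

Now suppose $W$ carries an invariant nondegenerate form and $S$ is totally isotropic. Up to a field automorphism, $S^\perp$ is dual to $W/S$. So $z(S^\perp)=z(W/S)$, and the entries of $\mathbf m(x|S^\perp)$ differ from those of $\mathbf m(x|W)$ by at most one.

The depth of $S$ in $S^\perp$ is at most $l$, so $z(S^\perp)-z(S^\perp/S)\ge d(2m_l-3)$. Thus $z(W)-z(S^\perp/S)\ge4d(m_l-1)$, and
$$\sum_{S\text{ totally isotropic}}q^{(z(S^\perp/S)-z(W))/4}\le2D.\tag{4.2}$$

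Fix one of the at most $q^j$ possible characteristic polynomials of $U$, and order its irreducible factors. A *flag* is a chain of submodules $0=U_0<U_1<\dots<U_t=U$ whose factors are simple and occur in this order. There are at most $2^jq^{j(\mu(x)-1)}$ flags, which proves the first assertion.

Iterating the lower bound in (4.1) inside $U$ shows that at least $q^{(z(U)-j)/2}$ flags end at $U$. Iterating the upper bounds gives
$$\sum_{\text{flags}}q^{(z(V/U)-z(V))/2}\le(2D)^jq^{-j/2},\qquad\sum_{\text{isotropic flags}}q^{(z(U^\perp/U)-z(V))/4}\le(2D)^j.$$
So each characteristic polynomial contributes at most $(2Dq^{1/2})^j$ to either sum of weights. Finally, $2q^{3/2}\le q^3$. ∎

By Lemma 2.2(1), every orbit on $j$-subspaces with $j\le n/8$ has size at least $q^{jn-O(j^2)}$. The first assertion of Lemma 4.1 then shows that $x_i$ fixes a given $j$-subspace with probability at most $q^{O(j^2)-j\nu(x_i)}$. Hence
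$$\mathbb E\,\#\{H\text{-invariant }j\text{-subspaces}\}\le q^{O(kj^2)-ja}\qquad(j\le n/8).\tag{4.3}$$

Let $\mathcal E_j$ be the event that the tuple is unobstructed and the least dimension of a nonzero submodule of $V$ or $V^*$ is $j$. An unobstructed reducible tuple lies in some $\mathcal E_j$ with $2\le j\le n/2$.

**Proposition 4.2.** *There is an absolute constant $C_1\geq1$ such that, if $a\ge0$ and $\delta\ge C_1k$, then $\mathbb P(\mathcal E_j)\le q^{-j\delta/8}$ for $2\le j\le n/2$.*

*Proof.* By duality, at the cost of a factor $2$, we may assume that the minimal submodule $U$ lies in $V$.

In the form cases, $U$ is nondegenerate or totally singular. (In the orthogonal case with $q$ even, the singular vectors of a totally isotropic submodule form a submodule of codimension at most one.) So $U$ belongs to one of $O(1)$ orbits $\mathcal O$ of $\Omega$. The order formulas for classical groups give $|\mathcal O|\ge q^{N-O(j)}$, with $N$ as specified below.

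*Case A: $I=\mathrm{GL}(V)$, or $U$ is nondegenerate.* Put $N=j(n-j)$ and $\Gamma=\Delta(V)-\Delta(U)-\Delta(V/U)$. Then
$$\prod_iw(x_i,U)=q^{\Gamma/2-(k-1)N}.$$
By Lemma 3.1, $\delta(U)$ and $\delta(V/U)$ are nonnegative and have sum at most $\delta$. So $\Delta(U)+\Delta(V/U)\le(n-j)\delta$, and $\Gamma\ge j\delta$.

*Case B: a form case with $U$ totally singular.* Put $N=jn-3j^2/2$, $W=U^\perp/U$ and $\Gamma=\Delta(V)-2\Delta(U)-\Delta(W)$. Then
$$\prod_iw'(x_i,U)=q^{\Gamma/4-(k-1)N}.$$
We again claim that $\Gamma\ge j\delta$. We have $\delta(V/U^\perp)=\delta(U)\ge0$ and $2\delta(U)+\delta(W)\le\delta$. If $\delta(W)\ge0$, it follows that $2\Delta(U)+\Delta(W)\le(n-j)\delta$, as required.

If $\delta(W)<0$, we use $\Delta(U^\perp)\ge\Delta(U)$ from Lemma 3.1:
$$\delta\ge\delta(U^\perp)+\delta(V/U^\perp)\ge\Delta(U)\Bigl(\frac1{n-j}+\frac1j\Bigr)\ge\frac{4\Delta(U)}n .$$
Thus $\Gamma\ge n\delta-2\Delta(U)\ge n\delta/2\ge j\delta$.

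*Conclusion.* In either case, the expected weight of $(x_i,U)$ is the same for all $U\in\mathcal O$. By Lemma 4.1 it is at most $(D(x_i)q^3)^j/|\mathcal O|$. Apply Markov's inequality to the sum over $U\in\mathcal O$ of the product of the $k$ independent weights. This gives
$$\mathbb P(\mathcal E_j)\le q^{-j\delta/4+O(jk)}\prod_iD(x_i)^j .$$
Since $D\le2^{D/240+O(1)}$, Lemma 3.2 gives $\prod D(x_i)\le q^{\delta/16+O(k)}$. The result follows for large $C_1$. ∎

## 5. Irreducible subgroups

Suppose that $H$ is irreducible, the tuple is unobstructed, and $H\not\ge\Omega$. The group $G=\Omega ZH$ depends only on the classes. Moreover $ZH$ lies in a maximal subgroup of $G$ that does not contain $\Omega$. There are at most $(nq)^{O(1)}$ conjugacy classes of such maximal subgroups [GLT, Hä].

By Aschbacher's theorem [As], in the form of [KL, Theorem 1.2.1 and Chapter 4], each of them lies in a subgroup $M\le I$ of one of the following types. For the first five types we also specify a ring $\mathcal A$ normalised by $M$.

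* **(T1)** $M$ is the stabiliser of a decomposition $V=V_1\oplus\dots\oplus V_\ell$ into $\ell\ge2$ blocks of dimension $e$. In the form cases, the blocks are orthogonal and similar (isometric if $\ell>2$), or they are two totally singular spaces. Put $\mathcal A=\prod\operatorname{End}(V_i)$.
* **(T2)** $M$ is the stabiliser of a vector space structure over an extension $E/F$ of prime degree. Put $\mathcal A=\operatorname{End}_E(V)$.
* **(T3)** $M$ consists of elements $g\otimes h$ on $V=V_1\otimes V_2$, where $2\le\dim V_2\le\dim V_1$. Put $\mathcal A=\operatorname{End}(V_1)\otimes1$.
* **(T4)** $V=V_0\otimes_{F_0}F$ for a proper subfield $F_0$. Here $\mathcal A=\operatorname{End}_{F_0}(V_0)$ and $M=I\cap F^\times\mathcal A^\times$.
* **(T5)** $I=\mathrm{GL}(V)$ and $M$ is the similarity group of a nondegenerate classical form. Put $\mathcal A=\operatorname{End}(V)$.
* **(T6)** $M=Z\times S_\ell$, where $\ell\in\{n+1,n+2\}$ and $V$ is the fully deleted permutation module.
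* **(T7)** $|M|\le q^{O(n)}$, and every nonscalar element of $M$ has $\nu\ge\sqrt n/2$.

Type (T7) covers the Aschbacher classes $\mathcal C_6$ and $\mathcal C_7$, and the members of $\mathcal S$ not covered by (T6). For $\mathcal S$, the two assertions are Liebeck's bound $|M/Z|<q^{3n}$ [Li] and [GS, Theorem 7.1].

For $\mathcal C_6$ and $\mathcal C_7$ the order bound is immediate. To bound $\nu$, take the normal subgroup $A$ of $M$ generated by $Z$ and the group of symplectic type, respectively the subgroup that does not permute the tensor factors. Nonscalar elements of $A$ have $\nu\ge\sqrt n$. Every $x\in M\setminus A$ has a nonscalar commutator with some $g\in A$, and $\nu([x,g])\le2\nu(x)$.

In all seven types, $|I:M|\ge q^{n^2/5}$ for large $n$.

Put $\kappa(x)=1-z(x)/n^2$.

**Lemma 5.1.** *For every $x\in I$, $|x^\Omega|\ge|I|^{\kappa(x)}q^{-O(n)}$.*

*Proof.* We have $|I:\Omega|\le q^2$. In the linear case, $|C_I(x)|\le q^{z(x)}$ suffices. In the form cases $|I|=q^{n^2/2+O(n)}$, so it suffices to show that $|C_I(x)|\le q^{(z(x)+n)/2}$.

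Write $V=\bigoplus W_l$ with each $W_l$ a cyclic $x$-module. Let $\dagger$ denote duality, twisted by the field automorphism in the unitary case. The numbers $h_{ll'}=\dim\operatorname{Hom}_x(W_l,W_{l'}^\dagger)$ are symmetric in $l,l'$, have sum $z(x)$, and satisfy $h_{ll}\le\dim W_l$.

Suppose $g,g'\in C_I(x)$ agree on $W=W_1\oplus\dots\oplus W_{l-1}$. Then $g-g'$ maps $W_l$ into $(gW)^\perp\cong\bigoplus_{l'\ge l}W_{l'}^\dagger$. Choosing $g$ one summand at a time gives
$$\log_q|C_I(x)|\le\sum_{l\le l'}h_{ll'}\le\frac{z(x)+n}2 .\qquad∎$$

The next estimate takes the place of Burness's fixed point ratio bounds [Bu], which concern elements of prime order.

**Proposition 5.2.** *For $M$ of any of the types (T1)–(T7) and every $x\in I$,*
$$|x^I\cap M|\le|M|^{\kappa(x)}q^{O(n)}.$$

*Proof.* Write $\kappa=\kappa(x)$, and note that $\mu(x)\ge(1-\kappa)n$. Type (T7) is trivial.

*Step 1: permutations.* We have $\sum_{\pi\in S_\ell}\ell^{\,\mathrm{cycles}(\pi)}=\ell(\ell+1)\cdots(2\ell-1)\le(2\ell)^\ell$. Hence
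$$\#\{\pi\in S_\ell:\mathrm{cycles}(\pi)\ge(1-\kappa)\ell-2\}\le2^\ell\ell^{\kappa\ell+2}\le(\ell!)^\kappa2^{O(\ell)}.\tag{5.1}$$
In type (T6), an element $\lambda\pi$ satisfies $\mu(\lambda\pi)\le\mathrm{cycles}(\pi)$, so (5.1) proves the result.

*Step 2: reduction to centralisers.* In types (T1)–(T4), let $B=I\cap\mathcal A$. In type (T5), let $B$ be the isometry group of the form. Then $B$ is normal in $M$.

Put $\theta=1$ for (T1)–(T4) in the linear case, and $\theta=\frac12$ otherwise. The descriptions in [KL, Chapter 4] give the following facts.

* When $\theta=\frac12$, the ring $\mathcal A$ is stable under the adjoint involution $*$ of the form.
* $B$ is a direct product of full classical groups, of dimensions $d_i$ over fields of orders $q_i$, with $\prod q_i^{d_i}\le q^n$.
* $|B|\le|\mathcal A|^\theta q^{O(n)}$.

Each factor of $B$ has at most $q_i^{O(d_i)}$ conjugacy classes [FG], so $B$ has at most $q^{O(n)}$. The number of $B$-orbits on any coset of $B$ in $M$ is at most the number of classes of $B$.

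At most $|M:B|^\kappa q^{O(n)}$ cosets of $B$ meet $x^I$. In types (T2)–(T5) this holds because $|M:B|\le q^n$. In type (T1), an element inducing $\pi$ on the blocks has $\mu\le e\cdot\mathrm{cycles}(\pi)$, so the claim follows from (5.1) and $|M:B|\ge\ell!/2$.

It now suffices to prove that every $x\in M$ satisfies
$$|C_B(x)|\ge|\mathcal A|^{\theta(1-\kappa(x))}q^{-O(n)},\tag{5.2}$$
since this gives $|x^B|\le|B|^{\kappa(x)} q^{O(n)}$. Let $\mathcal R$ be the centraliser of $x$ in $\mathcal A$.

*Step 3: $|\mathcal R|\ge|\mathcal A|^{1-\kappa}$.* In type (T1), let $W$ be the sum of the blocks in an $x$-cycle of length $l$, and let $g$ be the restriction of $x^l$ to one of these blocks. The cycle contributes to $\mathcal R$ a factor isomorphic to the centraliser algebra of $g$. Frobenius reciprocity gives $z(W)=l\,z(g)$. By (3.2),
$$\dim\mathcal R=e\sum_W\frac{z(W)}{\dim W}\ge\frac{e\,z(x)}n=(1-\kappa)\dim\mathcal A .$$
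Type (T2) reduces to the same calculation on extending scalars to $K$.

In type (T3), write $x=g\otimes h$. Then $V\otimes K$ has a filtration with $\dim V_2$ factors, on each of which $x$ acts as a scalar multiple of $g$. By (3.2), $z(x)/n^2\le z(g)/(\dim V_1)^2$, which is the claim.

In types (T4) and (T5), equality holds.

*Step 4: units and isometries.* A set of nonzero orthogonal idempotents of $\mathcal R$ has at most $n$ members. Considering the semisimple quotient of $\mathcal R$ therefore gives $|\mathcal R^\times|\ge2^{-n}|\mathcal R|$. This proves (5.2) when $\theta=1$.

Let $\theta=\frac12$. Since $x^*$ is a scalar multiple of $x^{-1}$, the ring $\mathcal R$ is $*$-stable. Let $\mathcal R^+$ be its set of $*$-fixed elements.

By Step 3, $\mathcal R_K=\mathcal R\otimes_{\mathbb F_p}K$ is a product of centraliser algebras of matrices whose sizes sum to at most $n\log_pq$. Extend $*$ linearly to $\mathcal R_K$, and write $1=\sum e_l$ as a sum of primitive orthogonal idempotents. Then
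$$\mathcal R_K=\bigoplus_{l,l'}e_l^*\mathcal R_Ke_{l'},$$
and $*$ interchanges the summands $(l,l')$ and $(l',l)$.

Both $e_l$ and $e_l^*$ project onto single Jordan blocks, so $\dim e_l^*\mathcal R_Ke_l\le\operatorname{rk}e_l$. The diagonal summands thus have total dimension at most $n\log_pq$. It follows that $|\mathcal R^+|\le|\mathcal R|^{1/2}q^{n/2}$.

The fibres of the map $\mathcal R^\times\to\mathcal R^+$, $u\mapsto u^*u$, are cosets of $\mathcal U=\{u\in\mathcal R:u^*u=1\}$. Hence $|\mathcal U|\ge|\mathcal R|^{1/2}q^{-O(n)}$. We have $\mathcal U\le C_B(x)$, except for quadratic forms in characteristic $2$. There the stabiliser in $\mathcal U$ of the quadratic form has index at most $q^n$ and lies in $C_B(x)$. This proves (5.2). ∎

**Proposition 5.3.** *After enlarging $C_1$, the following holds. If $a\ge0$ and $\delta\ge C_1k$, the probability that the tuple is unobstructed, $H$ is irreducible and $H\not\ge\Omega$ is at most $q^{-n\delta/6}$.*

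*Proof.* We have $\sum\kappa(x_i)-1=\delta/n$. By Lemma 5.1 and Proposition 5.2, the probability that $H$ lies in some $I$-conjugate of $M$ is at most
$$|I:M|\prod_i\frac{|x_i^I\cap M|}{|C_i|}\le|I:M|^{-\delta/n}q^{O(kn)}\le q^{-n\delta/5+O(kn)}.$$
Sum over the $(nq)^{O(1)}$ classes of subgroups $M$. ∎

## 6. Proof of Theorem 1

For the first bound we may assume $a\ge C_1k$, so that $\delta\ge a\ge C_1k$. Lemma 2.3 handles obstructed tuples. Inequality (4.3) and its dual handle $\mathcal E_j$ for $j\le8$, and Proposition 4.2 handles $j>8$. Proposition 5.3 handles irreducible $H$. The total is at most $q^{O(k)-a}$.

For the second bound, assume $a>0$. Discard all scalar generators, and then discard generators one at a time until $a\le2n$. This does not change $\min(a,n/2)$, and now $\sum\nu(x_i)\le3n$.

Rescale the generators with $\nu\le n/40$. Divide them into batches, each with total $\nu$ at most $n/20$, and all but at most one with total greater than $n/40$. Replace each batch by its product. At most $121$ elements remain.

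For invertible $A$ and $B$, we have
$$\operatorname{rk}(AB-1)=\operatorname{rk}(A-1)+\operatorname{rk}(B-1)$$
whenever the images of $A-1$ and $B-1$ meet trivially, both on $V$ and on $V^*$. Indeed, $ABv=v$ gives $(B-1)v=(A^{-1}-1)v$, so the first condition forces $v$ to be fixed by both $A$ and $B$. The second condition says that their fixed spaces span $V$.

Multiply in one factor at a time and apply Lemma 2.2(4). Outside an event of probability at most $nq^{O(1)-9n/10}$, the value of $\nu$ on each product is the total for its batch.

The new elements are independent, and their distributions are invariant under $\Omega$-conjugation. Conditional on their classes, they are therefore independent and uniform. The first bound, with $k\le121$, completes the proof. ∎

## 7. Proof of Theorem 2

Let $k=2$. By conjugation invariance we may fix $x$ and let only $y$ be random. In Lemma 7.1 and Proposition 7.2, the integer $s\ge1$ is fixed, implied constants may depend on $s$, and $n$ is large in terms of $s$. Put $T=\lfloor n/(8s^2)\rfloor$.

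**Lemma 7.1.** *Suppose $\mu(x)\le s$.*

* *In the form cases, choose $v\in V^s$ uniformly and put $\Gamma_t=((x^tv_l,v_j))_{j,l}$ for $1\le t\le T$.*
* *In the linear case, choose $(v,\phi)\in V^s\times(V^*)^s$ uniformly and put $\Gamma_t=(\phi_j(x^tv_l))_{j,l}$ for $1\le|t|\le T$.*

*Then every value of the sequence $(\Gamma_t)$ has at most twice the probability it has under the uniform distribution.*

*Proof.* In a form case, a nontrivial Fourier coefficient is the Gauss sum of $\operatorname{Tr}_{F/\mathbb F_p}\sum\xi_{tjl}(x^tv_l,v_j)$, for some $\xi\ne0$. The radical of its polar form is defined by
$$\sum_lP_{jl}(x)v_l=0\quad(1\le j\le s),\qquad P_{jl}(X)=\sum_{t=1}^T\bigl(\xi_{tjl}X^t\pm\overline{\xi_{tlj}}\,X^{-t}\bigr).$$
Here the bar is the field automorphism of the form.

Some $P_{jl}$ is nonzero, and then $\dim\ker P_{jl}(x)\le2Ts\le n/4$. By (2.1), the coefficient has absolute value at most $q^{-3n/8}$.

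In the linear case, averaging over $\phi$ gives the same bound, with $P_{jl}=\sum_{1\le|t|\le T}\xi_{tjl}X^t$. There are at most $q^{2s^2T}\le q^{n/4}$ characters, so Fourier inversion finishes the proof. ∎

**Proposition 7.2.** *If $a\ge0$ and $\nu(y)=s$, the probability that the pair is unobstructed and $H\not\ge\Omega$ is at most $(nq)^{O(1)}q^{-T/4}$.*

*Proof.* The hypothesis gives $\mu(x)\le s$. Rescale so that $N=y-1$ has rank $s$. Put $R=NV$ and
$$A_t=Nx^t|_R\in\operatorname{End}(R).$$
Write $y=gy_0g^{-1}$ with $g\in\Omega$ uniform. Let $v_1,\dots,v_s$ be the image under $g$ of a fixed basis of $(y_0-1)V$, and use it to identify $R$ with $F^s$.

In the form cases $\ker N=R^\perp$, so $Nw=\sum c_{ij}(w,v_j)v_i$ for a fixed invertible matrix $(c_{ij})$. Thus $A_t=(c_{ij})\Gamma_t$. The tuple $v$ is uniform on an orbit of density at least $q^{-O(1)}$ in $V^s$, by Lemma 2.2(1).

In the linear case, write $Nw=\sum\phi_i(w)v_i$, so that $A_t=\Gamma_t$. The stabiliser of $(v,\phi)$ has order at most $q^{(n-s)^2}$, so its orbit also has density at least $q^{-O(1)}$.

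By Lemma 7.1, every event concerning the sequence $(A_t)$ has at most $q^{O(1)}$ times its probability under the uniform distribution. We now go through the possibilities for $H$. Type (T7) cannot occur, since $s<\sqrt n/2$.

*(i) Cases giving linear conditions on the $A_t$.*

* Suppose $H$ has a submodule $0<U<V$. As the pair is unobstructed, $y$ is nontrivial on both $U$ and $V/U$. So $0<NU<R$, and every $A_t$ stabilises $NU$.
* In type (T1) with $e>s$, the element $y$ fixes every block, so $R=\bigoplus R_i$ with $R_i=NV_i$. Say $R_1\ne0$, and let $x$ induce $\pi$ on the blocks. Then $A_tR_1\le R_{\pi^t(1)}$. If $H$ is irreducible, $R_{\pi^t(1)}$ cannot equal $R$ for two consecutive values of $t$. The sequence $(R_{\pi^t(1)})$ has period at most $n$, with at most $s$ nonzero terms per period.
* In type (T2), $y$ is $E$-linear, since otherwise $\mu(y)\le n/2$. So $R$ is an $E$-space, and $A_t$ is $\sigma^t$-semilinear, where $\sigma$ is the automorphism of $E$ induced by $x$.
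* In type (T3), the second tensor factor of $y$ is scalar, since otherwise $\nu(y)\ge\sqrt n$. So $R=R_1\otimes V_2$. If $h$ is the second tensor factor of $x$, then $A_t\in\operatorname{End}(R_1)\otimes h^t$.
* In type (T4), write $x=\alpha x'$ and $y=\beta y'$ with $x',y'\in\mathcal A$. The $\beta^{-1}$-eigenspace of $y'$ has dimension greater than $n/2$, so $\beta\in F_0$. Hence $\operatorname{tr}A_t=\operatorname{tr}(Nx^t)\in\alpha^tF_0$.

In each case, for at least $\lfloor T/2\rfloor$ values of $t\in[1,T]$, the matrix $A_t$ lies in an additive subgroup of $\operatorname{End}(F^s)$ of index at least $q^{1/2}$. There are at most $(nq)^{O(1)}$ possibilities for the sequence of subgroups. These cases therefore have total probability at most $(nq)^{O(1)}q^{-T/4}$.

*(ii) Type (T5).* Here $x^*=\alpha x^{-1}$ for some $\alpha\in F^\times$. Also $y^*=y^{-1}$, because the fixed space of $y$ is not totally isotropic. Thus $N^*=-y^{-1}N$, and
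$$\overline{\operatorname{tr}A_t}=-\alpha^t\operatorname{tr}\bigl(y^{-1}|_R\,A_{-t}\bigr)\qquad(1\le t\le T).$$
The matrix of $y|_R$ is fixed. These relations hold for some $\alpha$ with probability at most $q^{O(1)-T}$.

*(iii) Type (T6), or type (T1) with $e\le s$.* An element of $M\cap y^I$ moves only boundedly many points, respectively acts nontrivially on only boundedly many blocks. So $|M\cap y^I|\le(nq)^{O(1)}$.

The number of conjugates of $M$ containing $x$ is at most $|C_I(x)|\,|x^I\cap M|/|M|\le|C_I(x)|$. The probability of this case is therefore at most $(nq)^{O(1)}|C_I(x)|/|y^\Omega|$.

Since $\mu(x)\le s$, some $s$-tuple generates $V$ as an $x$-module, and $C_I(x)$ acts freely on the orbit of this tuple. In the linear case this gives $|C_I(x)|\le q^{sn}$, while $|y^\Omega|\ge q^{2sn-O(1)}$.

In the form cases, $C_I(x)$ also preserves the sequence $(\Gamma_t)$. Lemma 7.1 then gives $|C_I(x)|\le2q^{sn-s^2T}$, while $|y^\Omega|\ge q^{sn-O(1)}$. In every case the probability is at most $(nq)^{O(1)}q^{-T}$. ∎

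*Proof of Theorem 2.* By Lemma 3.1(3) we may assume $a\ge0$. Let $s=\nu(y)\le\nu(x)$. Then $1\le\mu(x)\le s$ and $b\le2n$.

If $s\le6C_1$, apply Proposition 7.2.

If $s\ge n/10$, Lemma 3.2 gives $\delta\ge b/60$. We may assume $b\ge120C_1$, and Propositions 4.2 and 5.3 then give the bound $q^{O(1)-b/480}$.

Finally, suppose $6C_1<s<n/10$. Then $\delta\ge s/3\ge2C_1$. The same two propositions bound the total probability of the irreducible case and of the events $\mathcal E_j$ with $j\ge n/(10s)$ by $q^{O(1)-n/240}$.

For smaller $j$, Lemma 4.1 shows that $x$ has at most $(2q^s)^j\le q^{n/5}$ invariant $j$-subspaces $U$. Rescale $y$. If the pair is unobstructed and $U$ is $H$-invariant, then $0\ne(y-1)U\le U\cap(y-1)V$. By Lemma 2.2(4), this has probability at most $q^{O(1)-4n/5}$ for each $U$. Summing over $U$ and $j$, for both $V$ and $V^*$, completes the proof. ∎

**Application to stingray elements.** Let $x,y$ be stingray elements with $e_1+e_2=n$ and $e_i\ge2$, with no assumption on their orders. Exclude symplectic groups in characteristic $2$.

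Here $b=n-2$. An obstruction is either a common fixed vector in $V$ or $V^*$, or a containment of the irreducible part of one element in the fixed space of the other. The latter has probability at most $q^{O(1)-n}$ by Lemma 2.2(3). So, outside an event of probability $q^{O(1)-c'n}$ with $c'>0$ absolute, $H\ge\Omega$ exactly when $x$ and $y$ have no common nonzero fixed vector in $V$ or $V^*$.

## 8. Proof of Theorem 3

For a pair of eigenvalues $(\lambda,\lambda')$, let $d$ be the size of its Galois orbit and put $e=n-\mu_\lambda(x)-\mu_{\lambda'}(y)\ge a$. Its term in $\Sigma$ is $q^{-d(e+1)}$.

**Lemma 8.1.** *Suppose $a\ge0$ and $\mu_\lambda(x),\mu_{\lambda'}(y)\ge n/25$. Then*
$$\mathbb P(H\text{ is reducible})\ge q^{\,da-2de-O(1)}.$$
*In particular, if $d=1$ and $e=a$, the first bound of Theorem 1 is sharp up to a factor $q^{O(1)}$.*

*Proof.* We have $d\le625$. In the linear case, regard every subspace as totally singular.

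Let $f$ be the minimal polynomial of $\lambda$ over $F$. Its degree $d_1$ divides $d$, and $W=\ker f(x)$ is a vector space of dimension $\mu_\lambda(x)$ over $F(\lambda)$.

A tuple in $W^{d/d_1}$ generates a totally singular $x$-submodule if and only if it satisfies $O(1)$ homogeneous quadratic equations. These are equations over $F$, or over its subfield of index $2$ in the unitary case. By Warning's second theorem [LN, Chapter 6], $t$ such equations over a field of order $q_0$ have solution density at least $q_0^{-2t}$.

The tuples that are dependent over $F(\lambda)$ have density at most $q^{O(1)-n/25}$. Hence $x$ fixes at least $q^{d\mu_\lambda(x)-O(1)}$ totally singular $d$-spaces, and similarly for $y$.

The totally singular $d$-spaces form a single $\Omega$-orbit, of size at most $q^{dn}$. So the number $X$ of them fixed by $H$ satisfies $\mathbb EX\ge q^{-de-O(1)}$.

Any two of these $X$ subspaces span an invariant subspace of dimension between $d$ and $2d$. By (4.3), $\mathbb EX^2\le q^{O(1)-da}$. Now use $\mathbb P(X>0)\ge(\mathbb EX)^2/\mathbb EX^2$. ∎

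*Proof of Theorem 3.* Suppose first that $\Sigma\to0$. Then eventually $a\ge0$, since otherwise some term is at least $1$.

We also have $b\to\infty$. Indeed, suppose $b$ is bounded on a subsequence. Then $\mu(x),\mu(y)\ge(n-b)/2>n/3$ for large $n$, so the corresponding eigenvalues have degree at most $2$ over $F$. Their term in $\Sigma$ is at least $q^{-2(b+1)}$, a contradiction. Lemma 2.3 and Theorem 2 now give $\mathbb P(H\ge\Omega)\to1$.

Conversely, suppose $\Sigma$ is bounded away from $0$ on a subsequence. We show that $\mathbb P(H\not\ge\Omega)$ is bounded away from $0$ on a further subsequence. We may assume $a\ge0$.

The terms with $d>n/100$ or $e>n/100$ sum to at most $n^2q^{-n/100}$, and we discard them. After passing to a subsequence, and interchanging $x$ and $y$ if necessary, one of the following contributions is bounded away from $0$.

*(i) Terms with both multiplicities less than $0.95n$.* Both multiplicities are then at least $n/25$, so there are at most $625$ such terms. One of them has $e$ bounded, and Lemma 8.1 applies.

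*(ii) Terms with $\mu_{\lambda'}(y)\ge0.95n$.* Here $\lambda'$ is unique and lies in $F$, and $Y=\ker(y-\lambda')$ has codimension $s\le n/20$. Fix $x$, and let $X$ be the number of simple $x$-submodules of dimension at most $n/100$ that lie in $Y$.

An eigenvalue $\lambda$ of degree $d$ accounts for at least $q^{d(\mu_\lambda(x)-1)}$ simple submodules. By Lemma 2.2(2), each lies in $Y$ with probability $(1+o(1))q^{-ds}$. So $\mathbb EX$ is bounded away from $0$.

Distinct simple submodules meet trivially. Applying Lemma 2.2(2) to their sums gives $\mathbb EX^2\le\mathbb EX+2(\mathbb EX)^2$. Thus $\mathbb P(X>0)$ is bounded away from $0$, and $X>0$ implies (O1).

*(iii) The extra term.* If $1$ is an eigenvalue of both elements, the extra term is $q$ times an ordinary term, and (i) or (ii) applies. So assume $\mu_1(x)=0$. Then $N=y-1$ has bounded rank $s$.

Since $x-1$ is invertible, $x$ fixes a point $\mathcal Q$ of the affine space of quadratic forms polarising to the symplectic form. The rule $Nw\mapsto(w,Nw)$ defines a quadratic form on $R=NV$, which polarises to the restriction of the symplectic form. The element $y$ preserves $\mathcal Q$ exactly when this form equals $\mathcal Q|_R$.

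Choose the random basis of $R$ as in Proposition 7.2. The condition says that this basis has a prescribed Gram form for $\mathcal Q$. Applying Lemma 2.1 to $\mathcal Q$ and to the symplectic form shows that it has probability $(1+o(1))q^{-s}$. So (O2) holds with probability bounded away from $0$. ∎
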